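\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\renewcommand{\S}{{\mathbb{S}}}
\newcommand{\ps}{\pi^{\bf s}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[The embedding dimension of $\R P^6$ and $\R P^7$]{The embedding dimension of $\R P^6$ and $\R P^7$ and stable homotopy groups of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction and motivation}

The obstructions to embedding a closed smooth $n$-manifold into $\R^m$ come in three layers:

\begin{enumerate}[a)]
\item The normal bundle: it decides whether there is an immersion (Hirsch \cite{Hirsch}).
\item Double points: they give the complete obstruction when $2m\geq 3(n+1)$ (Haefliger \cite{Haefliger}).
\item Configurations of three or more points: they matter only when $2m<3(n+1)$, and they can distinguish smooth embeddings from piecewise linear ones (see Munson \cite{Munson}).
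\end{enumerate}

For real projective spaces the layers $a)$ and $b)$ have a large literature, collected in Davis's table \cite{Davis}. Still, the least dimension of a Euclidean space containing $\R P^n$ as a smooth submanifold has been unknown already for $n=6$ and $n=7$. The best published bounds that we know of are the following. Neither space embeds into $\R^8$, because $\R P^5$ does not (Levine \cite{Levine}, Mahowald \cite{Mahowald}). The space $\R P^6$ embeds into $\R^{11}$ (see \cite{HH}). The space $\R P^7$ embeds smoothly into $\R^{12}$ (see \cite{Davis}), and Rees \cite{Rees} embedded it piecewise linearly into $\R^{11}$. Gonz\'alez \cite{Gonzalez} pointed out that these are among the few projective spaces for which layer $c)$ could be nontrivial.

We settle both cases. The smooth embedding dimension of $\R P^6$ and of $\R P^7$ is $11$, although both spaces embed piecewise linearly into $\R^{10}$. In particular, the decisive obstruction does belong to layer $c)$.

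Our argument has a parallel in the work of Sz\H ucs and Terpai \cite{SzT}. They encode the projection of an immersion by sections of its normal bundle. This turns a geometric question into one about stable homotopy groups of projective spaces, where it is answered by studying attaching maps and deciding when a top cell splits off. Similar objects appear here for an embedding. A hypothetical embedding $\R P^6\subset\R^{10}$ has a normal field, so it projects to an immersion into $\R^9$. Such immersions are parametrized by a bundle of stunted projective spaces, and the simplest of them gives a stable splitting of the top cell of $\Sigma^2\R P^7$. It will turn out that this cell splits off even unstably, but never by a splitting that comes from the smooth structure.

Two ideas are borrowed. Extracting an obstruction from the fact that the normal sphere bundle bounds the complement goes back to Massey \cite{Massey} and Mahowald--Peterson \cite{MP}. Producing an embedding from a reducible Thom space is Browder's method \cite{BrowderICM}. The Kervaire class $\nu^2$ plays a role below; for Kervaire invariants as obstructions to embedding highly connected manifolds see \cite{ACR}.

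\section{Embeddings and their projections}\label{section:main}

\begin{thm}\label{thm:main}
\begin{enumerate}[a)]
\item $\R P^6$ has no smooth embedding into $\R^{10}$.
\item $\R P^7$ has a smooth embedding into $\R^{11}$.
\item $\R P^7$ has a piecewise linear embedding into $\R^{10}$.
\end{enumerate}
\end{thm}

{\bf Corollary:} Since $\R P^6\subset \R P^7$, the smooth embedding dimension of both spaces is $11$.

\medskip

{\bf Remark:} We recall that a smoothing of Rees's embedding has been attributed to unpublished work of Crabb and Steer. We know of no published proof of $b)$, and of no earlier claim of $a)$ or $c)$. The proofs below do not use Rees's embedding.

\medskip

Throughout, $M=\R P^6$ and cohomology has $\Z_2$ coefficients. We write $\lambda$ for the tautological line bundle and $x=w_1(\lambda)$. The Thom space of a bundle $\xi$ is $T\xi$, and $U$ is its Thom class. The letter $i$ denotes the inclusion of a bottom cell, and $\eta$, $\nu$ are the Hopf classes. The stable homotopy groups that we need are listed in the Appendix. Since $8\lambda$ is trivial over $M$, the stable normal bundle of $M$ is $\lambda$.

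\medskip

{\bf Definition:} A \emph{reduction} is a $3$-plane bundle $\xi$ over $M$ together with a stable isomorphism between $\xi$ and the stable normal bundle of $M$. The Pontryagin--Thom construction assigns to it a class
$$\beta(\xi)\in\ps_9(T\xi).$$
By \cite{Hirsch}, reductions correspond to immersions of $M$ into $\R^9$.

\medskip

{\bf Definition:} Let $K$ be the homotopy fibre of $Sq^2:K(\Z_2,3)\to K(\Z_2,5)$, and let $\iota\in H^3(K)$ be its fundamental class.

\medskip

For every reduction we have $Sq\,U=(1+x)U$, so there are maps $g:T\xi\to K$ with $g^*\iota=U$. Part $a)$ of the theorem rests on the following lemma, proved in Sections \ref{section:fibration} and \ref{section:independence}.

\begin{lemma}\label{lemma:main}
Let $\xi$ be any reduction and $g:T\xi\to K$ any map with $g^*\iota=U$. Then $g_*\beta(\xi)\neq0$ in $\ps_9(K)$.
\end{lemma}

To apply it we need a normal field.

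\begin{lemma}\label{lemma:field}
The normal bundle $N$ of a smooth embedding $M\subset\R^{10}$ has a nowhere zero section.
\end{lemma}

\begin{proof}
The zero section of the fibrewise one-point compactification $\S^N$ defines the stable cohomotopy Euler class of $N$ (see \cite{CrabbJames}). By Atiyah duality the group containing this class is
$$\ps_{10}(T(N\oplus N))\cong\ps_4(T(2\lambda))=\ps_4(\R P^8/\R P^1)=0.$$
Write $\Gamma=\Omega^\infty\Sigma^\infty$, and consider the bundle over $M$ whose fibre at $p$ is the space of paths from $0$ to $\infty$ in $\Gamma\S^{N_p}$. The vanishing of the Euler class says that this bundle has a section.

The sphere bundle $S(N)$ maps into it by sending a unit vector to its ray. On the fibres this is the stabilization $\S^3\to\Gamma\S^3$, an isomorphism on $\pi_j$ for $j\leq5$. Hence over the $5$-skeleton the section lifts to $S(N)$ up to homotopy. The obstruction to extending the lift over the $6$-cell is a stably trivial element of $\pi_5(\S^3)$, so it is zero.
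\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $a)$, assuming Lemma \ref{lemma:main}]
Suppose that $M\subset\S^{10}$. Let $C$ be the complement of an open tubular neighbourhood, so that $\partial C=S(N)$. Choose a section $s$ of $S(N)$. Its orthogonal complement $\xi$ is a reduction, and $S(N)/s(M)=T\xi$.

Let $X\in H^3(C)$ correspond to the Thom class under the isomorphism $H^3(C)\cong H^4(\S^{10},C)=\tilde H^4(TN)$. It is nonzero on the fibres of $S(N)$. The class $Sq^2X$ corresponds to $w_2(N)U=0$. Hence there is a map $f:C\to K$ with $f^*\iota=X$.

Every map $M\to K$ is null-homotopic. Indeed, in the exact sequence
$$H^2(M)\xrightarrow{Sq^2}H^4(M)\to[M,K]\to H^3(M)\xrightarrow{Sq^2}H^5(M)$$
both operations $Sq^2$ are isomorphisms. In particular $f\circ s$ is null-homotopic. So up to homotopy $f|_{S(N)}$ factors through a map $g:T\xi\to K$, and $g^*\iota=U$.

The hypersurface $S(N)\subset\S^{10}$ is framed. Its quotient map to $T\xi$ represents $\pm\beta(\xi)$, since the preimage of the zero section is a parallel copy of $M$. Thus the framed bordism class of $f|_{S(N)}$ is $\pm g_*\beta(\xi)$. But $(C,f)$ is a framed null-bordism of it. This contradicts Lemma \ref{lemma:main}.
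\end{proof}

\section{Stable homotopy theory tools}\label{section:tools}

\subsection{The Hopf invariant}

For a connected pointed complex $Y$ let
$$D_2Y=(E\Z_2)_+\wedge_{\Z_2}(Y\wedge Y).$$
A stable map $f$ from a space $A$ to $Y$ is a map $A\to\Gamma Y$. Composing it with the James--Hopf map $\Gamma Y\to\Gamma D_2Y$ gives a stable map $H(f)$ from $A$ to $D_2Y$. In the configuration space model of $\Gamma Y$, the James--Hopf map sends a labelled configuration to the configuration of its two-element subsets. The first three properties below follow from this description \cite{CMT}. The last one is the metastable exact sequence of Milgram \cite{Milgram}.

\begin{prop}\label{prop:Hopf}
\begin{enumerate}[a)]
\item If $e$ and $g$ are maps of spaces, then $H(g\circ f\circ e)=D_2(g)\circ H(f)\circ e$.
\item $H:\ps_n(Y)\to\ps_n(D_2Y)$ is a homomorphism for $n\geq 1$.
\item For a pointed complex $Z$ one has $H(f\wedge 1_Z)=\delta\circ(H(f)\wedge1_Z)$, where $\delta:D_2Y\wedge Z\to D_2(Y\wedge Z)$ is induced by the diagonal of $Z$.
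\item If $Y$ is $(d-1)$-connected, $d\geq2$ and $n\leq3d-2$, there is an exact sequence
$$\pi_n(Y)\to\ps_n(Y)\xrightarrow{H}\ps_n(D_2Y)\to\pi_{n-1}(Y)\to\ps_{n-1}(Y).$$
\end{enumerate}
\end{prop}

Recall that $D_2\S^k=\Sigma^k(\R P^\infty/\R P^{k-1})$.

\begin{lemma}\label{lemma:nu}
A generator of $\ps_6(\S^3)$ has Hopf invariant $i\in\ps_6(D_2\S^3)=\Z_2$. Twice a generator of $\ps_5(\S^2)$ has Hopf invariant $i\eta\in\ps_5(D_2\S^2)$.
\end{lemma}

\begin{proof}
The first statement follows from Proposition \ref{prop:Hopf} $d)$, because $\pi_6(\S^3)=\Z_{12}$ does not map onto $\ps_6(\S^3)=\Z_{24}$. By $c)$ with $Z=\S^1$, the Hopf invariant of a generator of $\ps_5(\S^2)$ is then not divisible by $2$. The group $\ps_5(D_2\S^2)=\ps_3(\R P^\infty/\R P^1)$ is $\Z_4$, and its element of order two is $i\eta$.
\end{proof}

\subsection{A functional operation}

For $z\in H^q(Y)$ let $P(z)\in H^{2q}(D_2Y)$ be the external square, let $u$ generate $H^1(B\Z_2)$, and let $\operatorname{tr}$ be the transfer from $Y\wedge Y$. The Steenrod squares act as follows (see \cite{Milgram}):
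$$Sq^k(u^jP(z))=\sum_l\binom{q+j-l}{k-2l}u^{j+k-2l}P(Sq^lz).$$
When $j=0$ one has to add $\sum_{2l<k}\operatorname{tr}(Sq^lz\otimes Sq^{k-l}z)$ to the right-hand side.

Put $b=P(\iota)\in H^6(D_2K)$ and $b'=uP(\iota)\in H^7(D_2K)$. Since $Sq^l\iota=0$ for all $l\geq2$, both $Sq^4b$ and $Sq^3b'$ are equal to $u^2P(Sq^1\iota)$. Thus
\begin{equation}\label{eq:relation}
Sq^4b+Sq^3b'=0.
\end{equation}

{\bf Definition:} Let $\varphi$ be a stable map from $Z$ to $D_2K$ that is zero in reduced cohomology. Extend $b$ and $b'$ to classes $\bar b$ and $\bar b'$ on its mapping cone. By \eqref{eq:relation}, the class $Sq^4\bar b+Sq^3\bar b'$ comes from a unique element of $H^{10}(\Sigma Z)=H^9(Z)$. This gives a well-defined element
$$\rho(\varphi)\in H^9(Z)/\left(Sq^4H^5(Z)+Sq^3H^6(Z)\right).$$
Like any stable functional operation, $\rho$ is additive in $\varphi$ and natural in $Z$.

\medskip

{\bf Definition:} A class $\beta\in\ps_9(K)$ is \emph{admissible} if $H(\beta)$ is zero in reduced cohomology. In that case we put
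$$\omega(\beta)=\rho(H(\beta))\in H^9(\S^9)=\Z_2.$$
The admissible classes form a subgroup, and $\omega$ is a homomorphism on it.

\begin{lemma}\label{lemma:Kervaire}
The class $i\nu^2\in\ps_9(K)$ is admissible, has $\omega(i\nu^2)=1$, and is not divisible by $2$.
\end{lemma}

\begin{proof}
The second factor $\nu:\S^9\to\S^6$ is a map of spaces, so $H(i\nu^2)=i\nu$ by Lemma \ref{lemma:nu}. On $\S^6\cup_\nu e^{10}$ the class $b$ pulls back to the generator and $b'$ pulls back to zero. As $Sq^4$ detects $\nu$, we get $\omega(i\nu^2)=1$.

For any $\varphi\in\ps_9(D_2K)$, the natural map from the cone of $2\varphi$ to the cone of $\varphi$ has degree $2$ on the attached cell. Hence $\rho(2\varphi)=0$, which gives the last statement.
\end{proof}

\section{The reduction given by the Hopf fibration}\label{section:fibration}

The quaternionic Hopf map induces a principal bundle
$$\pi:\R P^7\to\S^4$$
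with group $G=SO(3)$. It pulls the generator of $H^4(\S^4)$ back to $x^4$, so $\pi^*$ is injective. The action $\mu:\R P^7\times G\to\R P^7$ trivializes the vertical tangent bundle. Together with the standard stable framing of $\S^4$ this gives a stable framing of $\R P^7$.

The normal bundle of $M$ in $\R P^7$ is $\lambda$. So the framing makes $\xi_0=\lambda\oplus\varepsilon^2$ into a reduction, where $\varepsilon^k$ denotes the trivial bundle of rank $k$. We have $T\xi_0=\Sigma^2\R P^7$, and $\beta(\xi_0)$ is the class of the framed manifold $\R P^7$ in $\ps_7(\R P^7)$.

\begin{prop}\label{prop:model}
If $g:T\xi_0\to K$ satisfies $g^*\iota=U$, then $g_*\beta(\xi_0)$ is admissible and $\omega(g_*\beta(\xi_0))=1$.
\end{prop}

\begin{proof}
We pull the bundle $\pi$ back to its own total space, where it becomes trivial.

Put $Y=\Sigma^2(\R P^7_+)$ and regard $g$ as a map $Y\to K$, so that $g^*\iota=\Sigma^2x$. The fibrewise Pontryagin--Thom construction for $\pi$, suspended twice, is a stable map
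$$\Psi:\Sigma^5(\S^4_+)\to Y.$$
Let $e:\S^9\to\Sigma^5(\S^4_+)$ be the collapse map of the standard embedding $\S^4\subset\S^9$. Then $g\circ\Psi\circ e=\pm g_*\beta(\xi_0)$.

The pullback of $\pi$ along itself is $\R P^7\times G$, and it maps to $\R P^7$ by $\mu$. By the naturality of the Pontryagin--Thom construction,
\begin{equation}\label{eq:transfer}
\Psi\circ\Sigma^5\pi_+=\Sigma^2\mu_+\circ(1_{\R P^7_+}\wedge\ell),
\end{equation}
where $\ell\in\ps_5(\Sigma^2G_+)$ is the class of $G$ with its invariant framing.

Split $\Sigma^2G_+\simeq\S^2\vee\Sigma^2G$, the sphere corresponding to the unit of $G$, and write $\ell=\ell_0+\ell_1$ accordingly. We have $H(\ell_1)=0$ because $D_2(\Sigma^2G)$ is $5$-connected. The class $\ell_0$ is the framed bordism class of $SO(3)$, which is twice a generator of $\Z_{24}$ (Atiyah--Smith \cite{AS}). By Lemma \ref{lemma:nu}, $H(\ell)$ is $\eta$ on the bottom cell.

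Now put $\varphi=H(g\circ\Psi)$ and apply Proposition \ref{prop:Hopf} $a)$ and $c)$ to \eqref{eq:transfer}. The unit of $G$ acts as the identity, so $\varphi\circ\Sigma^5\pi_+$ is the composition
$$\S^5\wedge\R P^7_+\xrightarrow{\eta\wedge1}\S^4\wedge\R P^7_+\xrightarrow{\Delta}Y\wedge Y\xrightarrow{g\wedge g}K\wedge K\to D_2K,$$
where $\Delta$ is induced by the diagonal of $\R P^7$. This composition is zero in reduced cohomology. Since $\pi^*$ is injective, so is $\varphi$.

On $\S^4\wedge\R P^7_+$ the class $b$ pulls back to $\Sigma^4x^2$, and $b'$ pulls back to $0$. The cone of $\eta\wedge1$ is $(\S^4\cup_\eta e^6)\wedge\R P^7_+$. If $c_4$ and $c_6$ are the cohomology generators of its first factor, then
$$Sq^4(c_4x^2)=Sq^2c_4\cdot Sq^2x^2=c_6x^4.$$
There is no indeterminacy, because $Sq^4(1)=0$ and $Sq^3x=0$. Hence $\rho(\varphi\circ\Sigma^5\pi_+)=\Sigma^5x^4\neq0$. By naturality $\rho(\varphi)$ is the generator of $H^9(\Sigma^5\S^4_+)$. Finally, $e$ is a map of spaces of degree one, so $\omega(g_*\beta(\xi_0))=\rho(\varphi\circ e)=1$.
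\end{proof}

\section{Independence of the reduction}\label{section:independence}

\subsection{Reductions and stunted projective spaces}

Fix a large integer $L$. Every reduction is the orthogonal complement of a field of orthonormal $L$-frames in $\xi_0\oplus\varepsilon^L$. Such a field is a section of a bundle over $M$ whose fibre is the Stiefel manifold $O(L+3)/O(3)$.

Apply reflections to the standard frame of $\varepsilon^L$. This gives a subbundle $p:B\to M$ whose fibres are the stunted projective spaces
$$P(\xi_0\oplus\varepsilon^L)/P(\xi_0)\cong\R P^{L+2}/\R P^2.$$
All the other cells of the Stiefel manifold have dimension at least $7$ (see \cite{James}). Hence every reduction is given by a section of $B$.

The base points of the fibres form the section $s_0$ that gives $\xi_0$. The quotient $B/s_0(M)$ is the Thom space of $\xi_0\otimes\lambda'$ over $M\times\R P^{L-1}$, where $\lambda'$ is the tautological bundle of the second factor. Let $v\in H^3(B,s_0(M))$ be its Thom class and put $y=w_1(\lambda')$. Then
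\begin{equation}\label{eq:Sqv}
Sq\,v=(1+x+y)(1+y)^2v.
\end{equation}
In particular $Sq^1v=(x+y)v$, $Sq^2v=y^2v$ and $Sq^3v=(x+y)y^2v$. The Cartan formula gives
\begin{equation}\label{eq:kinvariant}
Sq^2Sq^1v+x^2Sq^1v=0.
\end{equation}

\begin{lemma}\label{lemma:section}
Every section $s$ of $B$ induces zero on $H^j(B,s_0(M))$ for $j\leq6$.
\end{lemma}

\begin{proof}
If $s^*v$ were $x^3$, the left-hand side of \eqref{eq:kinvariant} would pull back to $Sq^2x^4+x^6=x^6\neq0$. So $s^*v=0$. In degrees at most $6$, the $H^*(M)$-module $H^*(B,s_0(M))$ is generated by $v$, $Sq^1v$, $Sq^2v$ and $Sq^3v$.
\end{proof}

\subsection{The difference of two reductions}

Let $\zeta$ be the $3$-plane bundle over $B$ formed by the orthogonal complements of the frames. It is stably isomorphic to $p^*\xi_0$. This gives a stable retraction $r$ of $T\zeta$ onto the subspace $T\xi_0$ lying over $s_0(M)$. Put $A=T\zeta/T\xi_0$, and let $f$ be the stable section of $T\zeta\to A$ with $r\circ f=0$.

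The space $A$ is $5$-connected. Its reduced cohomology is the free $H^*(M\times\R P^{L-1})$-module on the class $W=Uv$ of degree $6$, and $Sq\,U=(1+x)U$.

Let $\xi=s^*\zeta$ be any reduction. The retraction $r$ takes $s_*\beta(\xi)\in\ps_9(T\zeta)$ to $\beta(\xi_0)$, since both come from the same stable Pontryagin--Thom map of $M$. Therefore
\begin{equation}\label{eq:difference}
s_*\beta(\xi)=\beta(\xi_0)+f\circ\gamma,
\end{equation}
where $\gamma$ is the image of $s_*\beta(\xi)$ in $\ps_9(A)$. By the Freudenthal theorem $\gamma$ is represented by a map of spaces $\S^9\to A$. For $z\in H^6(B,s_0(M))$, the value of $\gamma$ on $Uz$ is $\langle s^*z,[M]\rangle$. So $\gamma$ is zero in reduced cohomology by Lemma \ref{lemma:section}.

\begin{lemma}\label{lemma:difference}
Suppose that $a\in H^6(A)$ and $a'\in H^7(A)$ satisfy $Sq^4a+Sq^3a'=0$. Then their unique extensions to $A\cup_\gamma e^{10}$ satisfy the same equation.
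\end{lemma}

\begin{proof}
From \eqref{eq:Sqv} we obtain
\begin{align*}
Sq\,W&=\left(1+y+(x^2+xy+y^2)+y^3+(x^2y^2+xy^3)\right)W,\\
Sq^4W=Sq^3(yW)&=(x^2y^2+xy^3)W,\\
Sq^3(xW)&=(x^4+x^3y+x^2y^2+xy^3)W.
\end{align*}
Hence the only nonzero pair $(a,a')$ is $(W,yW)=(W,Sq^1W)$. We have to show that $Sq^4+Sq^3Sq^1$ vanishes on the extension of $W$.

Let $z$ be the fundamental class of $K(\Z_2,3)$. The map $(p,v):B\to M\times K(\Z_2,3)$ induces a stable map
$$\theta:A\to T\xi_0\wedge K(\Z_2,3)$$
with $\theta^*(Uz)=W$. Since $v\circ s:M\to K(\Z_2,3)$ is null-homotopic, $\theta\circ\gamma=0$. So $\theta$ extends to a stable map $\bar\theta$ defined on $A\cup_\gamma e^{10}$.

Put $R=U(Sq^2Sq^1z+x^2Sq^1z)$. Using $Sq^4z=0$ and the Cartan formula we find
$$(Sq^4+Sq^3Sq^1)(Uz)=U\left(Sq^3Sq^1z+x\,Sq^2Sq^1z+x^3Sq^1z\right)=Sq^1R.$$
By \eqref{eq:kinvariant} we have $\theta^*R=0$. The class $R$ has degree $9$, and $H^9(A\cup_\gamma e^{10})\to H^9(A)$ is injective. Hence $\bar\theta^*R=0$ as well, and $(Sq^4+Sq^3Sq^1)\bar\theta^*(Uz)=0$.
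\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:main}]
Since $w_2(\zeta)=0$, there is a map $F:T\zeta\to K$ with $F^*\iota=U$. Consider the class $F\circ f\circ\gamma\in\ps_9(K)$. Its Hopf invariant is $H(F\circ f)\circ\gamma$, so it is admissible. Apply Lemma \ref{lemma:difference} to the pullbacks of $b$ and $b'$ under $H(F\circ f)$. This shows that $\omega(F\circ f\circ\gamma)=0$.

By \eqref{eq:difference} and Proposition \ref{prop:model}, the class $F_*s_*\beta(\xi)$ is admissible and $\omega$ takes the value $1$ on it. This proves the lemma for the map $g_0:T\xi\to T\zeta\to K$ induced by $s$ and $F$.

Any other lift $g$ of $U$ differs from $g_0$ by the action of an element of $H^4(T\xi)=\{0,Sq^1U\}$. Hence $g_0\simeq\tau\circ g$, where $\tau:K\to K$ is either the identity or the result of acting on the identity by $Sq^1\iota$. Therefore $g_*\beta(\xi)\neq0$ too.
\end{proof}

This completes the proof of Theorem \ref{thm:main} $a)$.

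\section{Reducibility of $\Sigma^2\R P^7$}\label{section:reducible}

\begin{thm}\label{thm:reducible}
The double suspension of the covering map $h:\S^6\to\R P^6$ is null-homotopic. Equivalently, there is a map $\S^9\to\Sigma^2\R P^7$ of degree one.
\end{thm}

\begin{proof}
Put $Y=\Sigma^2\R P^6$. We write $\eta_k$ and $\nu_k$ for the suspended Hopf maps with target $\S^k$.

Let $\Lambda$ be the $3$-plane bundle over $\S^4$ associated to $\pi$, and let $E$ be the sphere bundle of $\Lambda\oplus\Lambda$. The map $E\to\R^2$ given by
$$(v_1,v_2)\mapsto(|v_1|^2-|v_2|^2,\langle v_1,v_2\rangle)$$
has $0$ as a regular value. Its zero set is the bundle of oriented frames of $\Lambda$, that is, $\R P^7$. Collapsing gives a map $c:E\to\Sigma^2\R P^7$ of degree one, which we may assume to be cellular.

The homomorphism $\pi_3(SO(3))\to\pi_3(SO(5))\cong\pi_3(SO(6))$ is multiplication by $2$. So $\Lambda\oplus\Lambda$ has a clutching function $\chi\in\pi_3(SO(5))$ that is divisible by $4$. By James and Whitehead \cite{JW}, $E\simeq(\S^4\vee\S^5)\cup e^9$, and the attaching map is $\pm[\iota_4,\iota_5]\pm\iota_5\circ J(\chi)$. Here $\iota_4$ and $\iota_5$ are the inclusions of the spheres.

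Let $a\in\pi_4(Y)$ and $t\in\pi_5(Y)$ be the restrictions of $c$ to the two spheres. The group $\pi_8(\S^5)$ is generated by $\nu_5$, so for some integer $k$ we have
\begin{equation}\label{eq:attaching}
\Sigma^2h=\pm[a,t]+t\circ(4k\nu_5)\qquad\text{in }\pi_8(Y).
\end{equation}
We show that both terms vanish.

The stabilization $\pi_5(Y)\to\ps_3(\R P^6)=\Z_8$ is an isomorphism, since its kernel is generated by $[i,i]$ and $\S^3$ is an $H$-space. Thus $4t$ is a multiple of $i\circ\eta_3\circ\eta_4$. As $\nu_5$ is a suspension, $t\circ(4k\nu_5)=(4kt)\circ\nu_5$. Let $\nu'$ be Toda's $2$-primary generator of $\pi_6(\S^3)$. Then $\eta_4\circ\nu_5=\Sigma\nu'\circ\eta_7$ and $\eta_3\circ\Sigma\nu'=0$ (see \cite[Chapter V]{Toda}). So the second term of \eqref{eq:attaching} is zero.

The group $\pi_4(Y)=\Z_2$ is generated by $i\circ\eta_3$, and $[i\circ\eta_3,t]=\pm[i,t\circ\eta_5]$. Since $2i=0$ in $\pi_3(Y)$, the first term vanishes by the following claim.

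\medskip

{\bf Claim:} $t\circ\eta_5$ is divisible by $2$ in $\pi_6(Y)$.

\medskip

{\it Proof of the claim:} Let $z_3$ and $z_4$ generate $H^3(Y)$ and $H^4(Y)$. The classes $Sq^4z_3$ and $z_3z_4$ vanish in $H^7(Y)$, hence also in the cone $Y\cup_te^6$. The cone of $t\circ\eta_5$ maps to the cone of $t$, so they vanish there too. The nonzero element $i\nu$ of $\ps_6(Y)=\Z_2$ is detected by $Sq^4z_3$. Therefore $t\circ\eta_5$ is stably trivial.

By Proposition \ref{prop:Hopf} $d)$, the stably trivial elements of $\pi_6(Y)$ form a quotient of $\ps_7(D_2Y)$. This group is cyclic. Indeed, $\eta$ on the bottom cell is zero already in $D_2\S^3=\Sigma^3(\R P^\infty/\R P^2)$, so $\ps_7(D_2Y)\cong H_7(D_2Y;\Z)$. The complex $D_2Y$ has two $7$-cells, and their cellular boundaries are nonzero, so its group of $7$-cycles has rank one.

The Stiefel manifold $V_2(\R^5)\simeq\Sigma^2\R P^2\cup e^7$ is stably parallelizable. Hence the attaching map of its top cell gives a stably trivial element of $\pi_6(Y)$, and in the cone of this element $z_3z_4\neq0$. Thus the functional cup product $z_3z_4$ maps the cyclic group of stably trivial elements onto $\Z_2$. It vanishes on $t\circ\eta_5$, which is therefore an even multiple of a generator.
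\end{proof}

\section{Geometric corollaries}

\subsection{Poincar\'e embeddings}

We use Browder's construction \cite{BrowderICM}. Put $Q=\R P^7$, let $k\geq2$, and let $\alpha\in\pi_{7+k}(\Sigma^kQ)$ have degree one. Regard $\alpha$ as a map into $\Sigma^k(Q_+)\simeq\S^k\vee\Sigma^kQ$, and put
$$C=\Sigma^k(Q_+)\cup_\alpha e^{8+k}.$$
Let $q:Q\times\S^k\to C$ be the map that collapses $Q\times\{*\}$.

The space $C$ is simply connected. By the theorems of van Kampen and Mayer--Vietoris, $(Q\times D^{k+1})\cup_qC$ is homotopy equivalent to $\S^{8+k}$. Consequently $(C,Q\times\S^k)$ is a Poincar\'e pair, once $q$ is replaced by its mapping cylinder. These data form a Poincar\'e embedding of $Q$ into $\S^{8+k}$.

\subsection{The piecewise linear embedding}

\begin{proof}[Proof of Theorem \ref{thm:main} $c)$]
Theorem \ref{thm:reducible} provides $\alpha$ for $k=2$, hence a Poincar\'e embedding of $Q$ into $\S^{10}$. The Browder--Casson--Sullivan--Wall theorem \cite[Chapter 11]{Wall} states that a simple Poincar\'e embedding of a closed PL manifold into a closed PL manifold, in codimension at least $3$, is realized by a locally flat PL embedding. Simplicity is automatic here, since the Whitehead groups of $\Z_2$ and of the trivial group vanish.
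\end{proof}

\subsection{The smooth embedding}

For a smooth embedding we have to control the stable class of $\alpha$. One more suspension makes this possible, because $\nu^2$ exists on $\S^4$.

\begin{lemma}\label{lemma:onto}
The stabilization $\pi_{10}(\Sigma^3\R P^7)\to\ps_7(\R P^7)$ is surjective.
\end{lemma}

\begin{proof}
The image contains the class of the covering map $\S^7\to\R P^7$. The quotient by this class is $\ps_7(\R P^\infty)=\Z_{16}\oplus\Z_2$. The image also contains a class $\alpha_1$ of degree one, by Theorem \ref{thm:reducible}, and the class $i\nu^2$, represented by $i\circ\nu_4\circ\nu_7$.

The mod $2$ Hurewicz homomorphism of $\R P^\infty$ is nonzero on $\alpha_1$ and zero on $i\nu^2$. Moreover, $i\nu^2$ is not divisible by $2$ in $\ps_7(\R P^\infty)$. This follows from Lemma \ref{lemma:Kervaire}, using a map $\Sigma^2\R P^\infty\to K$ that pulls $\iota$ back to $\Sigma^2x$. So the two classes are linearly independent modulo $2$, and they generate $\Z_{16}\oplus\Z_2$.
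\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $b)$]
The homomorphism $J:\pi_7(SO)\to\ps_7(\S^0)$ is surjective. So $Q$ has a stable framing with which it is framed null-bordant. By Lemma \ref{lemma:onto}, its class in $\ps_7(Q_+)$ is the stabilization of some $\alpha\in\pi_{10}(\Sigma^3Q)$ of degree one. Form $C$ from this $\alpha$, with $k=3$.

Frame $Q\times\S^3$ as the boundary of $Q\times D^4$. Its quotient map to $\Sigma^3(Q_+)$ represents $\pm\alpha$, which is zero in $C$. Hence there is a compact framed manifold $V^{11}$ with boundary $Q\times\S^3$, together with a map $V\to C$ extending $q$.

This is a degree one normal map to the Poincar\'e pair $(C,Q\times\S^3)$, and it is the identity on the boundary. For a simply connected target of odd dimension at least $5$ there is no surgery obstruction \cite{BrowderBook}. After surgeries in the interior of $V$ we may therefore assume that $V\to C$ is a homotopy equivalence.

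Then $(Q\times D^4)\cup V$ is a smooth homotopy $11$-sphere containing $Q$. By the $h$-cobordism theorem, the complement of a point in it is diffeomorphic to $\R^{11}$.
\end{proof}

{\bf Remark:} Theorem \ref{thm:main} leaves two possibilities, $9$ and $10$, for the piecewise linear embedding dimension of each of the two spaces. We do not decide between them.

\section*{Appendix: The stable homotopy groups used}

The following groups were computed by Liulevicius \cite{Liulevicius}:
$$
\begin{array}{c|c|c|c|c|c|c|c}
n&1&2&3&4&5&6&7\\
\hline
\ps_n(\R P^\infty)&\Z_2&\Z_2&\Z_8&\Z_2&0&\Z_2&\Z_{16}\oplus\Z_2
\end{array}
$$
The classes $i\eta$ and $i\eta^2$ are nonzero, because the Kahn--Priddy map sends them to $\eta^2$ and $\eta^3$. The class $i\nu$ is nonzero, because $Sq^4x\neq0$ in its cone while $Sq^4x=0$ in $\R P^\infty$. The exact sequence of the pair $(\R P^\infty,\R P^1)$ now gives
$$\ps_3(\R P^\infty/\R P^1)=\Z_4,\qquad\ps_4(\R P^\infty/\R P^1)=0.$$
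The $3$-skeleton of $\R P^\infty/\R P^1$ is $\S^2\vee\S^3$, and the $4$-cell is attached with degree $2$ to $\S^3$. So $\eta$ on the bottom cell is not killed, and it is the element of order two in $\Z_4$.

\end{document}
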